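\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\V}{\mathbb V}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\one}{\mathbf 1}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\Img}{Im}

\title{On Strong Embeddings of Random Tilings\\ in the Gaussian Free Field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a two-dimensional analogue of the Koml\'os--Major--Tusn\'ady theorem for the dimer model. In every liquid phase of a periodic planar bipartite graph, and in particular for uniform domino and lozenge tilings of the plane, the centered height function can be written as a discrete Gaussian free field plus a stationary field with all exponential moments. On a box of radius $N$ the two surfaces then differ by $O(\sqrt{\log N\log\log N})$, and no coupling achieves a smaller order. The coupling is explicit, and comes from a general embedding theorem for integer valued Lipschitz surfaces with convex interactions.
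\end{abstract}

\section{Introduction}

Let $S_k$ be a random walk whose steps have mean zero and variance one. Donsker's theorem says that the walk, seen from far away, is a Brownian motion. A strong embedding says that the two can be built together so as to stay close at every step. The basic result is the following, and its rate is optimal by \cite{Bartfai}.

\begin{thm}[Koml\'os, Major and Tusn\'ady \cite{KMT}]
If the steps have a finite exponential moment, the walk can be coupled with a Brownian motion $B$ so that $\Pp(\max_{k\le n}|S_k-B_k|\ge C\log n+z)\le Ce^{-cz}$ for all $z\ge0$.
\end{thm}

Chatterjee \cite{Chatterjee} reproved this for the simple random walk by Stein's method, hoping for an argument that extends to other settings. Bhattacharjee and Goldstein \cite{BG} carried his method over to walks and exchangeable bridges with increments in a finite set, under a third moment condition in the case of walks. The central object in both papers is a uniformly chosen lattice path. Here we ask the same question for lattice surfaces.

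The standard two-dimensional counterpart of the simple random walk is the height function of a random tiling, or more generally of a random perfect matching of a periodic planar bipartite graph. Kenyon, Okounkov and Sheffield \cite{KOS} classified the ergodic Gibbs measures of this model. Height differences have unbounded variance exactly in the \emph{liquid} phases. Donsker's theorem is replaced by convergence to the Gaussian free field, proved for dominos by Kenyon \cite{Kenyon} and since extended in many directions; see \cite{Boutillier,deT,Dubedat,GMT,BLR,Huang}. These theorems concern averages of the height against smooth test functions. The closest to ours is the functional invariance principle of Dub\'edat \cite{Dubedat} for isoradial graphs, whose preprint version remarks that the methods could also give a quantitative coupling with the limiting current. We know of no earlier coupling, for any liquid phase, that compares the two surfaces site by site.

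To state our results we need some notation. Let $\V$ be a connected, locally finite graph on which $\Z^2$ acts freely with finitely many orbits, and identify one orbit with $\Z^2$. To the edges attach, periodically, convex functions $V_{uv}:\Z\to\R\cup\{\infty\}$ that are finite at only finitely many points. A \emph{Lipschitz Gibbs surface} is a random function $H:\V\to\Z$, defined up to an additive integer, which has stationary increments and whose conditional law on any finite set, given its other values, is proportional to $\exp(-\sum V_{uv}(H(v)-H(u)))$; see \cite{Sheffield}. Normalizing by $H(0)=0$, its \emph{centered height function} is $h(x)=H(x)-\E H(x)$, $x\in\Z^2$. Dimer height functions are examples, with $\V$ the dual graph. Every vertex of $\V$ is at bounded distance from $\Z^2$, so nothing is lost by restricting $h$ to $\Z^2$.

By a \emph{Laplacian} we mean an operator $\cL f(x)=\sum_vc_v(f(x)-f(x+v))$ on $\Z^2$, where $c_v=c_{-v}\ge0$ is finitely supported and positive at the unit vectors. Its symbol and its matrix are
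\[
\lambda(\theta)=\sum_vc_v(1-\cos\theta\cdot v)\qquad\text{and}\qquad\Gamma=\tfrac12\sum_vc_vvv^{\sf T}.
\]
Every positive definite $\Gamma$ occurs, because the convex cone generated by the matrices $vv^{\sf T}$, $v\in\Z^2$, is dense in the semidefinite cone and so contains its interior. Call $f$ \emph{neutral} if it has finite support and zero sum. For such $f$ let $\cL^{-1}f$ be the solution of $\cL\psi=f$ that vanishes at infinity, and put $\cE(f)=\ip{f,\cL^{-1}f}$. The pairing is bilinear, also for complex functions. The \emph{free field} is the centered Gaussian field $\phi$ with $\phi(0)=0$ and ${\rm Var}\ip{f,\phi}=\cE(f)$ for real neutral $f$. We write $\Lambda_N=[-N,N]^2\cap\Z^2$, $\|\cdot\|_p$ for norms of random variables and $|\cdot|_p$ for norms of sequences.

We say that \emph{Strong Embedding} (SE) holds for $h$ and $\cL$ if $h$, the free field $\phi$ and a stationary field $D$ can be constructed on one probability space so that
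\begin{equation}\label{SE}
h(x)-\phi(x)=D(x)-D(0)\quad\text{for all }x,\qquad\|D(0)\|_p\le C\sqrt{p\log p}\quad\text{for all }p\ge2 .
\end{equation}
The error is then of order one at each site, although the variances of $h(x)$ and $\phi(x)$ diverge. Markov's inequality with $p=\log N+z$ gives, for $N\ge8$ and $z\ge0$,
\[
\Pp\Big(\max_{\Lambda_N}|h-\phi|\ge C\sqrt{(\log N+z)\log(\log N+z)}\Big)\le N^{-1}e^{-z}.
\]
By the Borel--Cantelli lemma along powers of two, $\max_{\Lambda_N}|h-\phi|=O(\sqrt{\log N\log\log N})$ almost surely.

\begin{thm}\label{dimers}
Let $h$ be the centered height function of any liquid Gibbs measure of the dimer model on a periodic planar bipartite graph. There is a positive definite matrix $\Gamma$, with $\det\Gamma=\pi^2$, such that SE holds for $h$ and every Laplacian with matrix $\Gamma$.
\end{thm}

The matrix $\Gamma$ is given in \eqref{Gamma}. For uniform domino tilings, with heights that jump by one, $\cL$ may be taken to be $\pi$ times the nearest neighbor graph Laplacian of the period lattice. The rate cannot be improved.

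\begin{thm}\label{lower}
For every coupling of a Lipschitz Gibbs surface with a free field, almost surely
\[
\liminf_{N\to\infty}\frac{\max_{\Lambda_N}|h-\phi|}{\sqrt{\log N\log\log N}}\ge c,
\]
where $c>0$ depends only on $\cL$.
\end{thm}

The free field has size $\log N$ on $\Lambda_N$. Theorem \ref{dimers} therefore transfers to tilings any property of the free field that survives a uniform perturbation of size $o(\log N)$, such as the first order behavior of its extremes and high points. We treat measures on the whole plane only, and not tilings of bounded domains.

Theorem \ref{dimers} is a case of the next result, which does not use exact solvability. Here $\nabla$ is the discrete gradient on $\Z^2$.

\begin{thm}\label{general}
Let $H$ be a Lipschitz Gibbs surface and $\cL$ a Laplacian. Suppose that for some $C$ and $\delta\in(0,1]$, and all large $L$, the following hold.
\begin{itemize}
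\item[\rm(A1)] $\log\E e^{\ip{B,\nabla h}}\le C|B|_2^2\log L$ for all $B:\Z^2\to\R^2$ supported in $\Lambda_L$.
\item[\rm(A2)] $\log\E e^{sh(x)}\le C(1+s^2)\log(2+|x|)$ for all $s\in\R$ and $x\in\Z^2$.
\item[\rm(A3)] $|\E e^{\ip{f,h}-\cE(f)/2}-1|\le CL^{-\delta}$ for all complex neutral $f$ supported in $\Lambda_L$ with $|f|_\infty\le L^{\delta-2}$ and $|\Img\cL^{-1}f|_\infty\le\delta\log L$.
\end{itemize}
Then SE holds for $h$ and $\cL$.
\end{thm}

The induction of \cite{Chatterjee,BG} rests on the fact that conditioning a bridge on its midpoint produces two smaller bridges. A surface conditioned on a curve is a surface with rough boundary values, for which no formulas are available. We condition instead on a noisy observation of the whole surface, and let the noise decrease. This is the stochastic localization of Eldan \cite{Eldan}, in the form given in \cite{EM}. It was used to embed sums of independent vectors in \cite{EMZ}. The closely related Polchinski flow was used in \cite{BH,BGH} to couple the sine-Gordon and $\mathcal P(\phi)_2$ fields with the free field. Those fields are perturbations of a Gaussian measure. The approximate harmonic coupling of \cite{Miller} needs a smooth, uniformly convex interaction, and the random fields of \cite{BK} are weakly dependent. A tiling has none of these properties.

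Our main task is to show that the best estimate of the surface from the noisy observation is nearly linear. Hypothesis (A3) concerns one box at a time, whereas the observation covers the plane. We use monotonicity to trap the conditioned surface between two surfaces that are conditioned in a single box. We must also show that the integrality of the heights is invisible at large scales, which we deduce from stationarity. For dimers, (A3) is proved by varying a determinant and constructing an approximate inverse of the Kasteleyn operator. This strategy is due to Dub\'edat \cite{Dubedat}; we need it on general periodic graphs and for test functions of polynomially growing strength.

In Section \ref{sec2} we construct the coupling, reduce Theorem \ref{general} to a bound on a drift, and prove Theorem \ref{lower}. The drift is bounded in Section \ref{sec3}. In Section \ref{sec4} we verify (A1)--(A3) for dimers. Constants $c,C$ depend only on the model and on $\cL$, and $\ip{x}=1+|x|$.

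\section{Bounds for couplings to Gaussian fields}\label{sec2}

In this section and the next we assume the hypotheses of Theorem \ref{general}. Let $W_t(x)$, $x\in\Z^2$, be independent standard Brownian motions, independent of $H$. For $t>0$ let $g_t$ be the convolution kernel of $t(\cL+t)^{-1}$, and set
\[
R=t^{-1/2},\qquad Y_t=h+W_t/t,\qquad X_t=h-g_t*Y_t,\qquad m_t=\E[X_t\mid\nabla Y_t].
\]
Thus $Y_t$ is the surface plus white noise of standard deviation $R$, and $X_t$ is the error of the linear filter that would be optimal for the free field. Since $g_t$ sums to one,
\begin{equation}\label{Xt}
X_t=(\cL+t)^{-1}(\cL h-W_t).
\end{equation}
The fields $X_t$ and $m_t$ are stationary. We take a version of $m_t$ that is a jointly measurable, translation equivariant function of $(t,\nabla Y_t)$.

For a smooth bounded local function $F$ of the increments, Gaussian integration by parts gives
\[
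\E[(\cL+t)m_t(x)F(Y_t)]=\E[\cL h(x)F(Y_t)-\partial_xF(Y_t)].
\]
For the free field the right side vanishes, by Stein's identity. So $m_t$ plays the part that the centered Stein coefficient plays in \cite{Chatterjee,BG}.

\begin{thm}\label{coupling}
There are centered Gaussian fields $\phi^s$, $s>0$, with covariance $(\cL+s)^{-1}$, such that
\begin{equation}\label{split}
X_s=\phi^s+\int_s^\infty g_t*m_t\,\frac{dt}t .
\end{equation}
If $\int_0^1\|g_t*m_t(0)\|_2\,dt/t<\infty$, then $D=\int_0^\infty g_t*m_t\,dt/t$ is stationary and $\phi=h-D+D(0)$ is a free field.
\end{thm}

\begin{thm}\label{drift}
Let $\beta=\delta/400$. For all large $R$ and all $2\le p\le R^\beta$,
\[
\|g_t*m_t(0)\|_p\le C\sqrt p\,(\log R)^{-2}.
\]
\end{thm}

We first collect some kernel estimates. For a function $s$ on the torus write $\check s(x)=(2\pi)^{-2}\int s(\theta)e^{i\theta\cdot x}d\theta$. Say that $s$ has \emph{order} $k$ if it is smooth away from one point $\theta_*$ and $|\partial^\alpha s|\le C_\alpha|\theta-\theta_*|^{k-|\alpha|}$ for all $\alpha$. Let $G(x)=(2\pi)^{-2}\int(\cos\theta\cdot x-1)\lambda(\theta)^{-1}d\theta$, so that $\cL^{-1}f=G*f$ for neutral $f$.

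\begin{lem}\label{kernels}
If $s$ has order $k\ge-1$, then $|\check s(x)|\le C\ip x^{-2-k}$. In particular $|\nabla^jG(x)|\le C\ip x^{-j}$ for $j=1,2,3$. For $R\ge2$, $g=g_t$ is a probability kernel with $\sum_xg(x)e^{c|x|/R}\le C$, and
\[
|g|_\infty\le\frac{C\log R}{R^2},\qquad|g|_2\le\frac CR,\qquad|\nabla g|_2\le\frac{C\sqrt{\log R}}{R^2},\qquad|\nabla g|_1\le\frac{C\log^2R}R .
\]
\end{lem}

\begin{proof}
Take a smooth dyadic partition of unity around $\theta_*$. Integration by parts bounds the contribution to $\check s(x)$ of the piece at distance $2^{-n}$ by $C2^{-n(k+2)}(1+2^{-n}|x|)^{-k-3}$. Summing gives the first claim, and the symbol of $\nabla^jG$ has order $j-2$.

The kernel $g$ is the law of the random walk with generator $-\cL$ at an exponential time of rate $t$. Hence $\sum g(x)e^{\xi\cdot x}=t/(t-\sum c_v(\cosh\xi\cdot v-1))\le2$ for $|\xi|\le c/R$. The next three bounds follow from the symbol $t/(t+\lambda)$ and $\lambda(\theta)\ge c|\theta|^2$. The last follows from the Cauchy--Schwarz inequality on $|x|\le CR\log R$ and the tail bound.
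\end{proof}

We use two standard facts about a square of side $r\ge2$ in $\Z^2$. The difference of two unit masses in the square is the divergence of a field $B$ supported there with $|B|_2^2\le C\log r$. Any $k$ with zero sum on the square is such a divergence with $|B|_2\le Cr|k|_2$. By the first fact and (A1),
\begin{equation}\label{subg}
\E\exp\Big(\frac{c\,(h(x)-h(y))^2}{\log^2(2+|x-y|)}\Big)\le2 .
\end{equation}
Optimizing over $s$ in (A2) gives $\|h(x)\|_p\le C(\sqrt{p\log(2+|x|)}+\log(2+|x|))$. With Lemma \ref{kernels} this yields, for $R\ge2$,
\begin{equation}\label{apriori}
\|m_t(0)\|_p\le\|X_t(0)\|_p\le C(\sqrt{p\log R}+\log R).
\end{equation}

\noindent\textit{Proof of Theorem \ref{coupling}:}
Let $\mathcal F_t$ be generated by $Y_s(x)-Y_t(0)$ for $s\le t$ and $x\in\Z^2$. This is a filtration. The differences $Y_s-Y_t=W_s/s-W_t/t$, $s\le t$, are independent of $(H,W_t)$, so $m_t=\E[X_t\mid\mathcal F_t]$. Define the innovation process
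\[
I_t=W_t+\int_0^t(X_s-m_s)\,ds,
\]
the integral converging by \eqref{apriori}. For $0<s<t$,
\[
W_t-W_s+\int_s^tX_u\,du=tY_t-sY_s-\int_s^tg_u*Y_u\,du .
\]
The right side is unchanged when one constant is subtracted from all the $Y_u$. Letting $s\to0$ shows that $I$ is adapted. Since $\mathcal F_t\subset\sigma(H,W_s:s\le t)$, each $I(x)$ is a continuous martingale, and these have the same covariations as $W$. By L\'evy's theorem they are independent Brownian motions.

Differentiating \eqref{Xt} gives
\[
dX_t=-(\cL+t)^{-1}(X_t\,dt+dW_t)=-(\cL+t)^{-1}(dI_t+m_t\,dt).
\]
The kernels decay exponentially, so all sums over sites converge in $L^2$. As $\cL h$ is bounded, $\|X_t(0)\|_2=O(t^{-1/2})$ as $t\to\infty$. We obtain \eqref{split} with $\phi^s=\int_s^\infty(\cL+t)^{-1}dI_t$, whose covariance is $\int_s^\infty(\cL+t)^{-2}dt=(\cL+s)^{-1}$.

As $s\to0$ the Wiener integrals $\phi^s(x)-\phi^s(0)$ converge in $L^2$ to a free field. Also $\nabla X_s-\nabla h=-\nabla g_s*Y_s\to0$ in $L^2$, by Lemma \ref{kernels} and \eqref{subg}. The last claim follows from \eqref{split}. \qed

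\medskip\noindent\textit{Proof of Theorem \ref{general}:}
By Theorem \ref{drift} with $p=2$, the second part of Theorem \ref{coupling} applies. Given $p\ge2$, choose $s$ with $s^{-1/2}=\max(R_0,p^{1/\beta})$, where $R_0$ is a large constant. By \eqref{split},
\[
D=X_s-\phi^s+\int_0^sg_t*m_t\,\frac{dt}t .
\]
The first term has $L^p$ norm at most $C\sqrt{p\log p}$ by \eqref{apriori}. So does the second, being Gaussian with variance at most $C\log p$. The third has norm at most $C\sqrt p$ by Theorem \ref{drift}. This is \eqref{SE}. \qed

\medskip\noindent\textit{Proof of Theorem \ref{lower}:}
Let $d=\lfloor\sqrt{\log N}\rfloor$. Inside $\Lambda_{N-1}$ choose $N$ boxes of radius $d$ that avoid the origin and are separated by more than the range of $\cL$. Let $x_i$ be the center of the $i$th box and $x_i'$ a point just outside it. Given $\phi$ off these boxes, the $\phi(x_i)$ are independent Gaussians of variance at least $c\log d$. For small $c_1$, each event $|\phi(x_i)-\phi(x_i')|\ge c_1\sqrt{\log N\log d}$ therefore has conditional probability at least $N^{-1/2}$. One of them occurs except with probability $e^{-\sqrt N}$, which is summable. But $|h(x_i)-h(x_i')|\le Cd=o(\sqrt{\log N\log d})$. \qed

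\section{The Comparison Step}\label{sec3}

In this section we prove Theorem \ref{drift}. Fix a large $R$, drop $t=R^{-2}$ from subscripts, and put
\[
\gamma=\delta/4,\qquad\beta=\gamma/100,\qquad\omega=(\log\log R)^2 .
\]
Note that $\log R=e^{\sqrt\omega}$, while $e^{\omega^k}=R^{o(1)}$ for every fixed $k$.

Let $r$ be an odd integer within $2$ of $R^{1-\gamma}$. Tile $\Z^2$ by $r\times r$ \emph{blocks}, one of them centered at $0$. Let $Q=\Lambda_\ell$ be a union of blocks with $|\ell-\omega R|\le r$. Let $\rho$ and $\bar\rho$ be the uniform probability vectors on the central block and on $Q$. The projection $\Pi$ averages a function over each block of $Q$ and sets it to zero off $Q$. Put
\[
\Pi^\perp k=\one_Qk-\Pi k,\qquad\Pi_0k=\Pi k-\ip{\bar\rho,k}\one_Q .
\]
Throughout the section we normalize $H$ and $h$ to vanish at $x_*=(\ell+1,0)$. This changes neither $X$ nor $\nabla Y$.

Call a real function $\psi$ \emph{tame} if it is supported in $\Lambda_{3\ell}$ and
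\[
|\psi|\le R^{2\beta},\qquad|\nabla\psi|\le R^{2\beta-1},\qquad|\cL\psi|\le R^{2\beta+\gamma-2}.
\]
We place a long, slowly tapered row of copies of $\psi$ along the horizontal axis. With $n_1=\lceil e^{\omega^5}\rceil$, $n_2=\lceil R^{5\beta}\rceil$ and $\mathbf d=(10n_1\ell,0)$, let
\[
\Psi=\sum_{a\in\Z}\min\{1,(2-|a|/n_2)_+\}\,\psi(\cdot-a\mathbf d),\qquad f=\cL\Psi .
\]
On $Q$ we have $\Psi=\psi$ and $f=\cL\psi$. The other copies serve only to make the tilt by $f$ nearly translation invariant. Define probability measures on pairs $(H,j)$, $j\in\Z$, by
\begin{align*}
\nu_0(dH,j)&\propto\exp\big(\ip{f,h}-\tfrac t2|\Pi(h+j-\psi)|_2^2\big)\Pp(dH),\\
\nu_\zeta(dH,j)&\propto\exp\big(\ip{\zeta,v}-\tfrac12|v|_2^2\big)\nu_0(dH,j),\qquad v=\sqrt t\,\Pi^\perp h,
\end{align*}
where $\zeta$ lies in the range of $\Pi^\perp$. The symbol $\nu_0$ always refers to the first line. Let $T=\ip{\rho,h+j-\psi}$. Let $\cB$ be the event that either $|\Pi(h+j-\psi)|_\infty>\log^3R$, or at least $R^\gamma$ blocks contain a point where $|\Pi^\perp h|>\log^3R$.

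\begin{thm}\label{compare}
Let $\psi$ be tame and let $\zeta$ be a standard Gaussian vector in the range of $\Pi^\perp$. Then $\nu_\zeta(j^2)\le C\ell^2$, and with probability at least $1-3\exp(-R^{\gamma/4})$,
\begin{equation}\label{good}
|\nu_\zeta(T)|\le e^{-c\omega^5}\qquad\text{and}\qquad\nu_\zeta(\cB)\le CR^{-10}.
\end{equation}
\end{thm}

\begin{proof}
Let $\eta=h-\Psi$ and $\bar\eta=\ip{\bar\rho,\eta}$. Let $\Pp_f$ be $\Pp$ tilted by $e^{\ip{f,h}}$.

\smallskip\noindent1. \textit{The tilted measure.}
Take $L=\lceil R^{1+6\beta}\rceil$. All test functions below are supported in $\Lambda_L$, and $L^{\delta-2}$ is much larger than $R^{3\gamma-2}$. Let $k$ be complex and neutral, with $|k|_\infty\le R^{3\gamma-2}$ and $|\Img G*k|_\infty\le\delta\log R$. Applying (A3) to $f+k$ and to $f$ gives
\begin{equation}\label{tilt}
\E_fe^{\ip{k,\eta}}=e^{\cE(k)/2}(1+O(R^{-\delta})).
\end{equation}
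Let $f_a=f(\cdot+a\mathbf d)$ for $0\le a\le n_1$. Tameness gives
\[
\cE(f)\le Cn_2\omega^2R^{4\beta}=R^{9\beta+o(1)},\qquad\cE(f-f_a)\le Cn_2(n_1/n_2)^2\omega^2R^{4\beta}=R^{-\beta+o(1)} .
\]
Applying (A3) to $f$, $2f$, $f_a$ and $2f_a-f$, we obtain
\begin{equation}\label{chi}
\E\Big(\frac{d\Pp_f}{d\Pp}\Big)^2\le2e^{\cE(f)},\qquad\E_f\Big(\frac{d\Pp_{f_a}}{d\Pp_f}-1\Big)^2=e^{\cE(f-f_a)}(1+O(R^{-\delta}))-1\le R^{-\beta/2}.
\end{equation}

\smallskip\noindent2. \textit{The quadratic weight.}
Let $F(\eta)=\exp(-\frac t2|\Pi_0\eta|_2^2)$, let $F_a(\eta)=F(\eta(\cdot+a\mathbf d))$, and let $Z=\E F(\phi)$ for a free field $\phi$. Put $\tilde G=G-G((\ell,0))$. By Lemma \ref{kernels}, $|\tilde G(x-y)|\le C\log(C\ell/\ip{x-y})$ for $x,y\in Q$, and hence $\sum_{y\in Q}\tilde G(x-y)^2\le C\ell^2$. The covariance of $\sqrt t\,\Pi_0\phi$ is $t\Pi_0\tilde G\Pi_0$. Its eigenvalues thus satisfy $\sum\mu_i\le C\omega^2\log R$ and $\sum\mu_i^2\le C\omega^4$. Therefore
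\begin{equation}\label{Z}
Z=\prod(1+\mu_i)^{-1/2}\ge e^{-C\omega^2\log R},\qquad\frac{\E F(\phi)^2}{Z^2}=\prod\frac{1+\mu_i}{\sqrt{1+2\mu_i}}\le e^{C\omega^4}.
\end{equation}

Now $F(\eta)$ is the average of $e^{i\ip{\kappa,\eta}}$ over $\kappa=\sqrt t\,\Pi_0\xi$, where $\xi$ is a white noise. Each $\kappa(x)$ has standard deviation at most $1/(Rr)$. For $x\in Q$, $G*\kappa(x)$ has variance at most $C\omega^2$. By the maximum principle, $|G*\kappa|$ is largest on $Q$. Hence
\[
|\kappa|_\infty\le R^{2\gamma-2}\qquad\text{and}\qquad|G*\kappa|_\infty\le\tfrac\delta4\log R,
\]
except with probability $R^3\exp(-c\log^2R/\omega^2)$, which is at most $Z^2/R$.

Let $\Phi$ be $F$, or a product $F_aF_b$ with $0\le a,b\le n_1$. Let $k$ be real and neutral, with $|k|_\infty\le CR^{2\gamma-2}$ and $|G*k|_\infty\le\frac\delta2\log R$. Represent each factor of $\Phi$ by its own $\kappa$ and apply \eqref{tilt} under the average. The Gaussian characteristic function is positive, so the relative error survives averaging, and
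\begin{equation}\label{transfer}
\E_f\big[\Phi(\eta)e^{i\ip{k,\eta}}\big]=(1+O(R^{-\delta}))\,\E\big[\Phi(\phi)e^{i\ip{k,\phi}}\big]+O(Z^2/R).
\end{equation}
The expectation on the right is real. In particular $\E_fF=Z(1+o(1))$ and $\E_fF_a^2\le e^{C\omega^4}Z^2$.

\smallskip\noindent3. \textit{The fractional part of the mean height.}
For $l\in\Z$ and real $z$ put
\[
\tau_l=\E_f\big[F(\eta)\exp(iz\ip{\rho-\bar\rho,\eta}+2\pi il\bar\eta)\big].
\]
We take $|z|\le z_0$, with $z_0$ a small constant. Since $|G*(\rho-\bar\rho)|_\infty\le C\log R$, \eqref{transfer} gives $|\Img\tau_0|\le CR^{-\delta}Z$. We claim that
\begin{equation}\label{tau}
|\tau_l|\le e^{-c\omega^5}Z\qquad\text{for }1\le|l|\le\omega^4 .
\end{equation}

As $H$ is integer valued,
\[
\Theta(H)=F(h-\psi)\exp\big(iz\ip{\rho-\bar\rho,h-\psi}+2\pi il\ip{\bar\rho,H}\big)
\]
is a function of the increments of $H$, and $|\tau_l|=|\E_f\Theta|$. Let $\Theta_a=\Theta(H(\cdot+a\mathbf d))$. Stationarity gives $\E_f\Theta_a=\E_{f_a}\Theta$. By \eqref{chi}, this differs from $\E_f\Theta$ by at most $R^{-\beta/4}e^{C\omega^4}Z$. Averaging over $1\le a\le n_1$ and using the Cauchy--Schwarz inequality,
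\begin{equation}\label{vdc}
|\tau_l|\le R^{-\beta/4}e^{C\omega^4}Z+\Big(\frac{e^{C\omega^4}Z^2}{n_1}+\max_{a\ne b}|\E_f\Theta_a\overline{\Theta_b}|\Big)^{1/2}.
\end{equation}

Let $\rho_a$, $\bar\rho_a$ and $Q_a$ be the translates of $\rho$, $\bar\rho$ and $Q$ by $a\mathbf d$. The taper equals one for $|a|\le n_1$. So, up to a constant of modulus one, $\Theta_a\overline{\Theta_b}=F_aF_b\,e^{i\ip{k,\eta}}$ with
\[
k=z(\rho_a-\bar\rho_a)-z(\rho_b-\bar\rho_b)+2\pi l(\bar\rho_a-\bar\rho_b).
\]
This $k$ is neutral. Since $|\nabla G*\bar\rho(x)|\le C/(\ell+|x|)$, we have $|G*(\bar\rho_a-\bar\rho_b)|_\infty\le C\log n_1$. As $|l|\log n_1\le C\omega^9$, \eqref{transfer} applies.

To bound its right side, take a finitely supported $\varphi$ that equals one on $Q_a$, vanishes on $Q_b$, and has $\ip{\varphi,\cL\varphi}\le C/\log n_1$. A logarithmic cutoff will do. The Gaussian variable $\ip{\cL\varphi,\phi}$ has variance $\ip{\varphi,\cL\varphi}$. It is independent of the increments of $\phi$ within $Q_a$ and within $Q_b$, and its covariance with $\ip{\bar\rho_a-\bar\rho_b,\phi}$ is one. Integrating it out,
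\[
\big|\E[F_a(\phi)F_b(\phi)e^{i\ip{k,\phi}}]\big|\le e^{-2\pi^2l^2/\ip{\varphi,\cL\varphi}}\,\E F(\phi)^2\le n_1^{-c}e^{C\omega^4}Z^2 .
\]
Substitution in \eqref{vdc} proves \eqref{tau}.

\smallskip\noindent4. \textit{Estimates under $\nu_0$.}
Let $\varkappa=t|Q|$, which is of order $\omega^2$. Then $\nu_0\propto F(\eta)e^{-\varkappa(\bar\eta+j)^2/2}\,\Pp_f$. Given $H$, the variable $\bar\eta+j$ is a discrete Gaussian, under both $\nu_0$ and $\nu_\zeta$, and $e^{|\bar\eta+j|}$ has bounded conditional mean. Since $|\bar\eta|\le C\ell$, we get $\nu_\zeta(j^2)\le C\ell^2$.

The sum $\sum_je^{-\varkappa(\bar\eta+j)^2/2}$ lies between $e^{-\varkappa/8}$ and $C$. So the normalizing constant $\mathcal Z$ of $\nu_0$ relative to $\Pp_f$ is at least $e^{-C\omega^2}Z$. By Step 2 and \eqref{chi}, every function $\Phi\ge0$ of $H$ satisfies
\begin{equation}\label{dens}
\nu_0(\Phi)\le e^{C\omega^4}(\E_f\Phi^2)^{1/2}\le\exp(R^{10\beta})(\E\Phi^4)^{1/4}.
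\end{equation}
The same holds for functions of two independent copies, with the constants squared.

By \eqref{tilt}, $\E_f\exp|\Pi_0\eta(x)|\le R^C$ for $x\in Q$. Since $\Pi(\eta+j)=\Pi_0\eta+\bar\eta+j$ on $Q$, \eqref{dens} shows that $\nu_0(T^2)\le e^{C\omega^4}$. It also shows that the first alternative in $\cB$ has $\nu_0$-probability $o(R^{-20})$.

For the second alternative, fix $J=\lceil R^\gamma\rceil$ points $x_i$ in different blocks, and $J$ signs. Then $\sum\pm\Pi^\perp h(x_i)=\ip{B,\nabla h}$ with $|B|_2^2\le CJ\log R$. By (A1) this sum exceeds $J\log^3R$ with probability at most $\exp(-cJ\log^4R)$. There are at most $(2|Q|)^J$ choices, so the second alternative has $\Pp$-probability at most $\exp(-R^\gamma)$. Using \eqref{dens} again, $\nu_0(\cB)\le R^{-20}$.

Next, Poisson summation in $j$ gives
\[
\mathcal Z\,\nu_0(e^{izT})=\sqrt{2\pi/\varkappa}\sum_le^{-(2\pi l-z)^2/2\varkappa}\,\tau_l .
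\]
The terms with $|l|>\omega^4$ contribute at most $e^{-c\omega^6}Z$. By Step 3, $|\nu_0(\sin zT)|\le\epsilon$ for $|z|\le z_0$, where $\epsilon=e^{-c\omega^5}$. Hence $|\nu_0(T)|\le\epsilon/z+z\,\nu_0(T^2)$ for $0<z\le z_0$. Taking $z=\sqrt\epsilon$ gives $|\nu_0(T)|\le e^{-c\omega^5}$, with a new $c$.

\smallskip\noindent5. \textit{The scales below $r$.}
Let $v,v'$ come from two independent copies of $H$, and put $O=\ip{v,v'}$. The vector $v'$ has zero sum on each block. So (A1) gives
\[
\E[e^{sO}\mid v']\le\exp(Cs^2tr^2|v'|_2^2\log R).
\]
By \eqref{subg} and Jensen's inequality, $\E\exp(c|v'|_2^2/(\omega^2\log^2R))\le2$. Hence $\E e^{sO}\le2$ for $|s|\le R^\gamma/\log^2R$. By \eqref{dens}, $\nu_0^{\otimes2}(e^{s|O|})\le\exp(3R^{10\beta})$ for $s=R^\gamma/(4\log^2R)$. Jensen's inequality now gives $\nu_0^{\otimes2}(\exp(R^{\gamma/2}|O|))\le2$. So, with $q=R^{\gamma/4}$,
\[
\|e^{qO}-1\|_{L^2(\nu_0^{\otimes2})}\le CR^{-\gamma/4}.
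\]

For $\Phi\in L^2(\nu_0)$ let $N_\Phi(\zeta)=\nu_0(\Phi\,e^{\ip{\zeta,v}-|v|_2^2/2})$. The Ornstein--Uhlenbeck operator with correlation $q^{-1/2}$ is a contraction from $L^2$ to $L^q$, by Nelson's theorem \cite{Nelson}. It acts on $e^{\ip{\zeta,v}-|v|_2^2/2}$ by replacing $v$ with $q^{-1/2}v$. Therefore
\[
\|N_\Phi-\nu_0(\Phi)\|_q^2\le\nu_0^{\otimes2}\big(\Phi\Phi'(e^{qO}-1)\big)\le CR^{-\gamma/4}\nu_0(\Phi^2).
\]
By Markov's inequality, $|N_\Phi-\nu_0(\Phi)|\le R^{-\gamma/9}\nu_0(\Phi^2)^{1/2}$ except with probability $e^{-q}$. Apply this to $\Phi=1$, $T$ and $\one_\cB$. Since $\nu_\zeta(\Phi)=N_\Phi/N_1$, Step 4 gives \eqref{good}.
\end{proof}

\noindent\textit{Proof of Theorem \ref{drift}:}
We have $|g-g*\rho|_1\le Cr|\nabla g|_1\le CR^{-\gamma}\log^2R$. By \eqref{apriori} and stationarity it is thus enough to bound $\|\ip{\rho,m}\|_p$. The hypotheses are invariant under $H\mapsto-H$, so we need only treat the positive part.

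Assign to each vertex of $\V$ a \emph{cell} in $\Z^2$, equivariantly and so that points of $\Z^2$ are their own cells. Let $U$ be the set of vertices with cell in $Q$. Let $\cG$ be generated by $Y$ and the values of $H$ off $U$. By Jensen's inequality it suffices to show that
\begin{equation}\label{goal}
\big\|\big(\E[\ip{\rho,h}\mid\cG]-\ip{\rho,g*Y}\big)_+\big\|_p\le C\sqrt p\,(\log R)^{-2}.
\end{equation}
Given $\cG$, the law of $H$ on $U$ is the Gibbs law multiplied by
\begin{equation}\label{post}
\exp\sum_{x\in Q}\big(b(x)h(x)-\tfrac t2h(x)^2\big),\qquad b=tY .
\end{equation}
Write $Y=h+R\xi$, where $\xi$ is a white noise.

\smallskip\noindent1. \textit{A barrier.}
Let $u=g*\Pi Y$, so that $(\cL+t)u=t\Pi Y$. For $x$ in the central block,
\[
(g*Y-u)(x)=\ip{\Pi^\perp g_x+\one_{Q^c}g_x,Y},\qquad g_x=g(x-\cdot).
\]
Use $|\Pi^\perp g_x|_i\le Cr|\nabla g|_i$ for $i=1,2$, the tail and supremum bounds of Lemma \ref{kernels}, and \eqref{subg}. They give
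\begin{equation}\label{uloc}
\|\ip{\rho,g*Y-u}\|_p\le C\sqrt p\,(R^{-\gamma}+e^{-c\omega})\log^3R .
\end{equation}

Let $M=\sqrt p\log^3R$. Let $\mathcal A_0$ be the event that $|h|\le M/2$ on $Q$. Let $\mathcal A_1$ be the event that
\[
|u|\le M,\qquad|\nabla u|\le R^{\beta-1},\qquad|\Pi Y|\le R^{\beta+\gamma}\qquad\text{on }\Lambda_{4\ell}.
\]
By \eqref{subg}, $\Pp(\mathcal A_0^c)\le R^{-10p}$. On $\mathcal A_0$, the contribution of $h$ to each of the three quantities is at most half the stated bound, by Lemma \ref{kernels}. The contributions of $R\xi$ are Gaussian, with standard deviations at most $C$, $C\sqrt{\log R}/R$ and $R/r$. As $p\le R^\beta$, it follows that $\Pp(\mathcal A_1^c)\le2R^{-10p}$.

For a small constant $c_0$, the function
\[
w(x)=10M\,\frac{\cosh(c_0x_1/R)+\cosh(c_0x_2/R)}{\cosh(c_0\ell/4R)}
\]
satisfies $(\cL+t)w\ge0$. Moreover $w\ge10M$ off $\Lambda_{\ell/4}$, and $\ip{\rho,w}\le CMe^{-c\omega}$. On $\Lambda_{4\ell}$ we have $|\nabla^iw|\le Me^{C\omega}R^{-i}$ for $i=0,1,2$.

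Let $\psi=\chi(u+w)$, where the cutoff $\chi$ equals one on $\Lambda_{2\ell}$, vanishes off $\Lambda_{3\ell}$, and has $|\nabla^i\chi|\le C\ell^{-i}$. Then $\psi$ is a function of $\Pi Y$, and it is tame on $\mathcal A_1$. Put
\[
\zeta=\sqrt t\,\Pi^\perp(Y+\psi)=\Pi^\perp\xi+\sqrt t\,\Pi^\perp(h+\psi).
\]
Condition on $H$ and $\Pi\xi$. On $\mathcal A_0\cap\mathcal A_1$, $\zeta$ is then a standard Gaussian vector shifted by a vector of squared norm at most $R^{5\beta}$. By the Cameron--Martin formula and the Cauchy--Schwarz inequality, \eqref{good} fails with conditional probability at most
\[
\exp(R^{5\beta}/2)\big(3\exp(-R^{\gamma/4})\big)^{1/2}\le R^{-10p}.
\]
Let $\mathcal A$ be the event that $\mathcal A_1$ and \eqref{good} both hold. It belongs to $\cG$, and $\Pp(\mathcal A^c)\le4R^{-10p}$.

\smallskip\noindent2. \textit{Monotonicity.}
On $\mathcal A$, sample $(\tilde H,j)$ from $\nu_\zeta$, independently of $H$ given $\cG$. Put $H'=\tilde H+j$ and $h'=\tilde h+j$. Given its values off $U$, the law of $H'$ on $U$ has the form \eqref{post}, with $b$ replaced by
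\[
b'=\cL\psi+t\Pi\psi+\sqrt t\,\zeta=(\cL+t)\psi+t\Pi^\perp Y\ge tY=b\qquad\text{on }Q .
\]

Reveal $H$ and $H'$ off $U$. Whenever a revealed vertex has $H>H'$, reveal its neighbors, and continue as long as possible. Let $\mathcal C$ be the set of revealed vertices with $H>H'$. On the unrevealed set, $H$ and $H'$ are conditionally independent Gibbs surfaces with ordered boundary values and with fields $b\le b'$. Convexity of the $V_{uv}$ gives Holley's lattice condition \cite{Holley}, so $H'$ stochastically dominates $H$ there. Consequently, for $x\in Q$,
\begin{equation}\label{holley}
\E[h(x)-h'(x)\mid\cG]\le\E[(h(x)-h'(x))\one_{x\in\mathcal C}\mid\cG].
\end{equation}

Suppose that $\mathcal A_0$ holds, that $(\tilde H,j)\notin\cB$, and that some $x$ in the central block belongs to $\mathcal C$. Then a path on which $H>H'$ joins $x$ to the complement of $U$. The cells along this path move by bounded steps. So they visit at least $c\ell/r>R^\gamma$ blocks contained in $Q\setminus\Lambda_{\ell/4}$. At these cells $h'\le h+C\le M$. On the other hand $\psi\ge9M$ on these blocks. By the definition of $\cB$, we have $h'\ge7M$ throughout all but fewer than $R^\gamma$ of them. This is a contradiction.

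On $Q$ we have $|h-h'|\le C\ell+|j|$. Hence \eqref{holley}, Theorem \ref{compare} and the Cauchy--Schwarz inequality give, on $\mathcal A$,
\[
\E[\ip{\rho,h}\mid\cG]\le\ip{\rho,u+w}+e^{-c\omega^5}+C\ell\big(R^{-10}+\Pp(\mathcal A_0^c\mid\cG)\big)^{1/2}.
\]
The last term has $L^p$ norm at most $R^{-1}$. Also $e^{-c\omega}$ is smaller than any power of $1/\log R$. With \eqref{uloc}, this bounds the contribution of $\mathcal A$ to \eqref{goal}. By \eqref{apriori}, the contribution of $\mathcal A^c$ is at most $\Pp(\mathcal A^c)^{1/2p}\|X(0)\|_{2p}\le C\sqrt p/R$. \qed

\section{Proof of Theorem \ref{dimers}}\label{sec4}

We begin with the facts we need from \cite{KOS}. Let $\one_e$ indicate that the edge $e$ is in the matching, and let $p_e=\E\one_e$. The height $H$ lives on the faces. It changes across $e$ by $\pm\one_e$ plus a fixed integer, the sign depending on which side the white endpoint lies. The Gibbs property makes $H$ a Lipschitz Gibbs surface, with potentials that are linear on their supports.

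Each edge $e$ joins a white vertex $\mathsf w_e$ in a cell $x_e\in\Z^2$ to a black vertex $\mathsf b_e$ in the cell $x_e+v_e$. Let $K_e$ be its real Kasteleyn weight, with the magnetic field included. The Kasteleyn operator is $Ku(x)=\sum_vK_vu(x+v)$, where $u(x)$ lists the values at the black vertices of the cell $x$. Its symbol is $K(\theta)=\sum_vK_ve^{i\theta\cdot v}$, and we put $P=\det K(\theta)$. Let $K^{-1}$ be convolution with the Fourier coefficients of $K(\theta)^{-1}$. The edges form a determinantal process with kernel $\cK(e,e')=K_eK^{-1}(\mathsf b_e,\mathsf w_{e'})$. That is, for finitely supported $d$,
\begin{equation}\label{det}
\E\prod_e(1+d(e)\one_e)=\det(1+d\cK).
\end{equation}

In a liquid phase one of two cases occurs; see \cite[\S4.4 and Theorem 5.1]{KOS} and, for the vanishing of the cofactors, also \cite[Theorem 1]{KO}.
\begin{itemize}
\item[(i)] $P$ has two zeros $\theta_+$ and $\theta_-=-\theta_+$ on the torus, and at each of them $dP$ is a real isomorphism from $\R^2$ to $\mathbb C$.
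\item[(ii)] $P$ has one zero $\theta_+=\theta_-$, which is a node with two complex conjugate branches, and the matrix $\adj K$ vanishes there.
\end{itemize}

Fix dual paths from the base face to its translates by the two unit vectors. Their signed crossing numbers $\iota(e)\in\Z^2$ satisfy $\nabla h(x)=\sum_e\iota(e-x)(\one_e-p_e)$. As in \cite{KOS}, the cells are chosen so that $v_e$ records the crossings of $e$ with the translates of these paths. Thus $v_e=\mathsf O\sum_x\iota(e-x)$, where $\mathsf O$ is a rotation by a right angle. For finitely supported $B$ we have
\begin{equation}\label{AB}
\ip{B,\nabla h}=\sum_eA(e)(\one_e-p_e),\qquad A(e)=\sum_xB(x)\cdot\iota(e-x),\qquad|A|_2\le C|B|_2 .
\end{equation}

\begin{lem}\label{poles}
There is a decomposition $K(\theta)^{-1}=q_++q_-$ in which $q_\pm$ is smooth away from $\theta_\pm$ and $\chi_\pm=Kq_\pm$ is smooth everywhere. Near $\theta_\pm$ we have $q_\pm=N_\pm/P_\pm$, with $N_\pm$ and $P_\pm$ analytic and $P_\pm(\theta_\pm)=0$. The forms $\alpha_\pm=dP_\pm(\theta_\pm)$ are real isomorphisms from $\R^2$ to $\mathbb C$, $\alpha_-$ is a multiple of $\bar\alpha_+$, and
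\begin{equation}\label{res}
\tr(dK\,N_\pm)=\alpha_\pm\qquad\text{at }\theta_\pm .
\end{equation}
\end{lem}

\begin{proof}
In case (i) use a smooth partition of unity, with $N_\pm=\adj K$ and $P_\pm=P$. Here $P(-\theta)=\overline{P(\theta)}$, and \eqref{res} is Jacobi's formula.

In case (ii), factor $P=P_+P_-$ near the node. The functions $P_\pm$ are local holomorphic coordinates and $\adj K$ vanishes at their origin. So $\adj K=N_+P_-+N_-P_+$ for some analytic $N_\pm$. The identity $K\adj K=P_+P_-I$ shows that $P_\pm$ divides $KN_\pm$. Let $q_+$ be $N_+/P_+$ times a cutoff, and let $q_-=K^{-1}-q_+$. The linear terms of $\tr(dK\adj K)=dP$ give \eqref{res}.
\end{proof}

In particular $q_\pm$ has order $-1$, and $|\cK(e,e')|\le C\ip{x_e-x_{e'}}^{-1}$. Define a real matrix $J$ by $\alpha_+(Ja)=i\alpha_+(a)$. Then $J^2=-1$, so $J\mathsf O$ is symmetric with determinant one. Exchanging the labels $\pm$ changes the sign of $J$, so we may assume that $J\mathsf O$ is positive definite. Set
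\begin{equation}\label{Gamma}
\Gamma=\pi(J\mathsf O)^{-1},
\end{equation}
and let $\cL$ be any Laplacian with this matrix.

\begin{lem}\label{A1}
Condition {\rm(A1)} holds.
\end{lem}

\begin{proof}
In \eqref{AB}, the edges with $|A(e)|>1/2$ contribute at most $2|A|_2^2$. So we may assume that $|A|\le1/2$. Then $e^A\le(1+A)e^{A^2}$, and \eqref{det} gives
\[
\E e^{\sum A(e)\one_e}\le e^{|A|_2^2}\det(1+S),\qquad S={\rm sgn}(A)|A|^{1/2}\cK|A|^{1/2}.
\]
Now $|\det(1+S)|\le\exp(\tr S+\frac12\|S\|_{\rm HS}^2)$ and $\tr S=\sum A(e)p_e$. Finally,
\[
\|S\|_{\rm HS}^2\le C\sum_{e,e'}\frac{|A(e)||A(e')|}{\ip{x_e-x_{e'}}^2}\le C|A|_2^2\log L .\qedhere
\]
\end{proof}

Integrality lets us remove the logarithm in (A1) for height differences.

\begin{lem}\label{A2}
Suppose that $A$ is real and finitely supported, and that $\sum A(e)\one_e$ is constant modulo $2\pi$. Then $\log\E\exp\sum A(e)(\one_e-p_e)\le C(1+|A|_2^2)$. Consequently {\rm(A2)} holds.
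\end{lem}

\begin{proof}
Let $n=1+|A|_2^2$, and call $e$ large if $|A(e)|>1/4$. There are at most $16n$ large edges. For $u\in\{\pm1,\pm i\}$ put $d_u=u\tan A$ on the other edges. On large edges put $d_{\pm1}=0$ and $d_{\pm i}=e^{\pm iA}-1$. Let $Z_u=\det(1+d_u\cK)$.

Since $1\pm i\tan A=e^{\pm iA}/\cos A$, the product $\prod(1+d_{\pm i}(e)\one_e)$ has constant argument and modulus at least one. By \eqref{det}, $|Z_{\pm i}|\ge1$. Also $1\pm\tan A\ge e^{\pm A-CA^2}$ for $|A|\le1/4$. Use this for $Z_1$, and together with Jensen's inequality for $Z_{-1}$. The large edges contribute at most $4n$ to the exponent, so
\begin{equation}\label{four}
\E\exp\sum A(e)(\one_e-p_e)\le e^{Cn}|Z_1Z_{-1}Z_iZ_{-i}| .
\end{equation}

Let $b(x)^2=\min(1,\max_{x_e=x}|A(e)|)$, so that $\sum b^4\le n$ and $|d_u|\le Cb^2$. Then $Z_u=\det(1+S_u)$, where $S_u=(d_u/b^2)\,b\cK b$ on the support of $b$. The symbol of $\cK$ has norm at most $k(\theta)^2$, where $k=C\,{\rm dist}(\theta,\{\theta_\pm\})^{-1/2}$. The set $\{k>s\}$ has measure at most $Cs^{-4}$.

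Let $\mathcal F$ be the Fourier transform. Cwikel's estimate \cite{Cwikel} states that the singular values of $k\mathcal Fb$ satisfy $s_j\le C(n/j)^{1/4}$. We recall its proof, which applies on $\Z^2$. Split $b$ and $k$ into dyadic level sets. The pairs of levels whose product is a given power of two form an orthogonal sum. So the pairs with product at most $\tau$ give an operator of norm at most $C\tau$. The remaining pairs give squared Hilbert--Schmidt norm at most $\sum_xb(x)^2\int_{k>\tau/b(x)}k^2\le Cn/\tau^2$. Now take $\tau=(n/j)^{1/4}$.

It follows that $s_j(S_u)\le C(n/j)^{1/2}$. Let $\mathcal M=\prod_u(1+S_u)$. Each $S_u-uS_1$ has rank at most $16n$, so $\mathcal M$ differs from $\prod_u(1+uS_1)=1-S_1^4$ by an operator of rank at most $64n$. This gives $s_j(\mathcal M-1)\le C(n/j)^2$ for $j>200n$. For $j\le200n$ the same bound follows by expanding the product. By Weyl's inequality,
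\[
|\det\mathcal M|\le\prod_j(1+Cn^2/j^2)\le e^{Cn}.
\]
With \eqref{four} this proves the first claim.

Write $h(x)=\ip{B,\nabla h}$ with $|B|_2^2\le C\log(2+|x|)$. For $s\in2\pi\Z$ the variable $sh(x)$ is constant modulo $2\pi$, so the first claim gives (A2). Other values of $s$ follow by Jensen's inequality.
\end{proof}

\begin{lem}\label{A3}
Condition {\rm(A3)} holds with $\delta=1/25$.
\end{lem}

\begin{proof}
1. \textit{Reduction.}
Let $\psi=G*f$. By Lemma \ref{kernels} and neutrality, for large $L$,
\begin{equation}\label{psi}
|\nabla^j\psi(x)|\le L^{2\delta-j}(1+|x|/L)^{-j-1}\quad(j=1,2),\qquad|\Img\psi|\le\delta\log L .
\end{equation}
For $|x|>3L$ we also have $|\psi(x)|\le CL^{1+\delta}/|x|$. So multiplying $\psi$ by a smooth cutoff at a radius $L'\ge10L$ preserves \eqref{psi}. It changes $f$ by a neutral function supported in $\Lambda_{CL'}$, whose $\ell^1$ norm is $O_L(1/L')$. The change in $\ip{f,h}$ is bounded in $L'$, and tends to zero in probability by \eqref{subg}. Also $\ip{\psi,\cL\psi}$ converges to $\cE(f)$. It therefore suffices to prove
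\begin{equation}\label{laplace}
\log\E e^{\ip{\cL\psi,h}}=\tfrac12\ip{\psi,\cL\psi}+O(L^{21\delta-1})
\end{equation}
uniformly over finitely supported $\psi$ satisfying \eqref{psi}.

Put
\[
\epsilon(x)=L^{4\delta-2}(1+|x|/L)^{-3},\qquad a(x)=\mathsf O\Gamma\nabla\psi(x).
\]
Then $Ja=\pi\nabla\psi$ by \eqref{Gamma}, and $|a|^2+|\nabla a|\le C\epsilon$. Summing by parts, $\ip{\cL\psi,h}=\ip{B,\nabla h}$ with $B=\Gamma\nabla\psi+O(\epsilon)$. So \eqref{AB} holds with
\begin{equation}\label{Aa}
A(e)=a(x_e)\cdot v_e+O(\epsilon(x_e)).
\end{equation}
Let $K_A$ be the Kasteleyn operator with weights $K_ee^{A(e)}$.

\smallskip\noindent2. \textit{An approximate inverse.}
Extend $\alpha_\pm$ and $\bar\alpha_\pm$ complex linearly to $\mathbb C^2$. The vectors $\zeta_\pm=\pm Ja-ia$ satisfy
\[
\alpha_\pm(\zeta_\pm)=0,\qquad\bar\alpha_\pm(\zeta_\pm)=-2i\bar\alpha_\pm(a).
\]
Let $\partial_\pm$ denote the pointwise derivative $\zeta_\pm\cdot\nabla_\theta$. Because $\partial_\pm P_\pm$ vanishes at $\theta_\pm$, the function $\partial_\pm q_\pm$ still has order $-1$, with constants $O(|a|)$. Writing $z=x-y$ and evaluating $a$ at $x$, define
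\[
\cQ(x,y)=\sum_\pm e^{\pm i\pi(\psi(x)-\psi(y))}\,(q_\pm+\partial_\pm q_\pm)^\vee(z).
\]
The exponentials have modulus at most $L^{7\delta}$, so $|\cQ(x,y)|\le CL^{7\delta}\ip z^{-1}$.

For an edge with $x_e=x$ and $v_e=v$, \eqref{Aa} gives
\[
e^{A(e)}e^{\pm i\pi(\psi(x+v)-\psi(x))}=1+i\zeta_\pm\cdot v+O(\epsilon(x)).
\]
Also $a(x+v)=a(x)+O(\epsilon(x))$. At the level of symbols,
\[
(K+\partial_\pm K)(q_\pm+\partial_\pm q_\pm)=\chi_\pm+\partial_\pm\chi_\pm+\partial_\pm K\,\partial_\pm q_\pm,
\]
and the last term has order $-1$ with constants $O(|a|^2)$. Hence
\[
K_A\cQ(x,y)=\sum_\pm e^{\pm i\pi(\psi(x)-\psi(y))}(1-i\zeta_\pm\cdot z)\check\chi_\pm(z)+O\big(L^{7\delta}\epsilon(x)\ip z^{-1}\big).
\]
The $\check\chi_\pm$ decay faster than any power. So, within the same error, we may replace the exponential by $1\pm iJa\cdot z$ and drop the terms quadratic in $a$. The sum becomes $(1-a\cdot z)(\check\chi_++\check\chi_-)(z)$. This is the identity kernel, as $\chi_++\chi_-=I$. Thus
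\[
K_A\cQ=1+E,\qquad|E(x,y)|\le CL^{7\delta}\epsilon(x)\ip{x-y}^{-1}.
\]

The norm of $E$ on $\ell^1$ is at most $CL^{11\delta-1}\le1/2$. So $\cR=\cQ(1+E)^{-1}$ is a right inverse of $K_A$ whose columns vanish at infinity. We have $\cR-\cQ=-\cQ E(1+E)^{-1}$ and
\[
\sum_y\epsilon(y)\ip{x-y}^{-2}\le CL^{4\delta-2}(1+|x|/L)^{-2}\log L .
\]
The Cauchy--Schwarz inequality now gives
\begin{equation}\label{RQ}
|\cR(x,y)-\cQ(x,y)|\le C\sup_{y'}|\cQ E(x,y')|\le CL^{19\delta-2}(1+|x|/L)^{-1}.
\end{equation}

\smallskip\noindent3. \textit{The kernel near the diagonal.}
Let $|\alpha_\pm|$ be the absolute value of the Jacobian of $\alpha_\pm:\R^2\to\mathbb C$. Integrate by parts outside a small disc around $\theta_\pm$. The boundary term is given by the formula $\partial_{\bar w}(1/w)=\pi\delta_0$ in the coordinate $w=\alpha_\pm(\theta-\theta_\pm)$, and we find
\[
(\partial_\pm q_\pm)^\vee(z)=-i(\zeta_\pm\cdot z)\check q_\pm(z)-\frac{\bar\alpha_\pm(\zeta_\pm)}{4\pi|\alpha_\pm|}N_\pm(\theta_\pm)e^{i\theta_\pm\cdot z}.
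\]
Insert this in $\cQ(x+v_e,x)$ and multiply by $e^{A(e)}$. The first order terms containing $\check q_\pm$ cancel. With \eqref{RQ} we obtain, for $x=x_e$,
\begin{equation}\label{edge}
e^{A(e)}K_e\cR(\mathsf b_e,\mathsf w_e)=p_e+\lambda_e(a(x))+O\big(L^{19\delta-2}(1+|x|/L)^{-1}\big),
\end{equation}
where
\[
\lambda_e(a)=\sum_\pm\frac{i\bar\alpha_\pm(a)}{2\pi|\alpha_\pm|}K_eN_\pm(\theta_\pm)(\mathsf b_e,\mathsf w_e)\,e^{i\theta_\pm\cdot v_e}.
\]
By \eqref{res},
\[
\sum_{e:\,x_e=x}(a\cdot v_e)\lambda_e(a)=\sum_\pm\frac{\bar\alpha_\pm(a)\alpha_\pm(a)}{2\pi|\alpha_\pm|}.
\]
For real $a$ the right side is $\pi^{-1}|\det(a,Ja)|$, which equals $\nabla\psi\cdot\Gamma\nabla\psi$. Both sides are quadratic polynomials in $\nabla\psi$, so the sum equals $\nabla\psi\cdot\Gamma\nabla\psi$ in the complex case too.

\smallskip\noindent4. \textit{Variation of the determinant.}
Let $V=K_A-K$, which is finitely supported. The columns of $(1+K^{-1}V)\cR-K^{-1}$ are annihilated by $K$. Their Fourier transforms are therefore supported on $\{\theta_\pm\}$, so they are exponential polynomials. They vanish at infinity, and so they are zero.

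Let $d=e^A-1$ and $\cK_A(e,e')=K_e\cR(\mathsf b_e,\mathsf w_{e'})$. On any finite set of edges containing the support of $A$, the identity just proved reads $(1+\cK d)\cK_A=\cK$. Hence $1+\cK d$ is invertible, with inverse $1-\cK_Ad$.

Apply all this to $s\psi$, $0\le s\le1$. By \eqref{det}, $Z(s)=\E\exp(s\sum A(e)\one_e)$ does not vanish, and
\[
\frac{Z'(s)}{Z(s)}=\sum_eA(e)e^{sA(e)}\cK_{sA}(e,e)=\sum_eA(e)p_e+s\sum_x\nabla\psi\cdot\Gamma\nabla\psi+O(L^{21\delta-1}).
\]
Here we used \eqref{Aa}, \eqref{edge} and $|A(e)|\le CL^{2\delta-1}(1+|x_e|/L)^{-2}$. Finally, $\sum_x\nabla\psi\cdot\Gamma\nabla\psi$ differs from $\ip{\psi,\cL\psi}$ by $O(L^{4\delta-1})$. Integrating over $s$ gives \eqref{laplace}, and $21\delta-1\le-\delta$.
\end{proof}

Lemmas \ref{A1}, \ref{A2} and \ref{A3} verify the hypotheses of Theorem \ref{general}, and \eqref{Gamma} gives $\det\Gamma=\pi^2$. This proves Theorem \ref{dimers}. \qed

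\end{document}
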